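\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\epsilon}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Global well-posedness and scattering for the defocusing, cubic nonlinear Schr\"odinger equation in $H^{1/2}(\R^3)$ via a decomposition in time frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We show that the defocusing, cubic nonlinear Schr\"odinger equation in three dimensions is globally well-posed in the critical space $\dot H^{1/2}(\R^3)$, and that the solution scatters for every $u_0\in H^s(\R^3)$, $s\ge 1/2$. No symmetry or a priori bound is assumed. The main step shows that, once the incoming radiation is removed, the solution decays almost like $e^{-c|\omega|^{1/2}}$ in the time frequency $\omega$.

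\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)=|u|^2u,\qquad u(0,x)=u_0(x),\qquad x\in\R^3 .
\end{equation}
The symmetry $u\mapsto\lambda^{-1}u(t/\lambda^2,x/\lambda)$ preserves the $\dot H^{1/2}$ norm, and the local theory reaches this regularity.

\begin{theorem}
(\ref{nls}) is locally well-posed in $\dot H^{1/2}$ and in $H^s$, $s\ge1/2$. Data that are small in $\dot H^{1/2}$ give global solutions which scatter.
\end{theorem}
\pf See \cite{CW,Tao}. \done

\noindent Local well-posedness fails for $s<1/2$ \cite{CCT}. The mass $\|u(t)\|_2^2$ and the energy
$$E(u(t))=\frac12\int|\nabla u|^2dx+\frac14\int|u|^4dx$$
are conserved, so $H^1$ solutions are global. They scatter by \cite{GV}.

It has long been conjectured that the same is true wherever the local theory applies. Global well-posedness was proved for $s>11/13$ in \cite{B} by a high-low decomposition, and for $s>5/6$ in \cite{CKSTT1} by the I-method. Scattering was obtained for $s>4/5$ in \cite{CKSTT2}, for $s>5/7$ in \cite{D1} using the linear-nonlinear decomposition of \cite{R}, and for $s>49/74$ in \cite{Su}. The range $s>1/2$ was reached in \cite{D2} for radial data, and recently by Su and Zhao \cite{SZ} for all data. At $s=1/2$, \cite{KM} proved scattering for solutions that are assumed to stay bounded in $\dot H^{1/2}$. See \cite{D3,SW} for critical results under additional assumptions on the data.

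Our result includes the endpoint.

\begin{theorem}\label{main}
If $u_0\in\dot H^{1/2}(\R^3)$, then the solution of (\ref{nls}) is global. If $u_0\in H^s(\R^3)$ with $s\ge1/2$, then $\sup_t\|u(t)\|_{H^s}<\infty$, and there are $u_\pm\in H^s$ with
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^s}=0 .$$
\end{theorem}

\hd{Remark:} The range of $s$ is optimal. One part of the critical conjecture is not proved here, namely scattering for $\dot H^{1/2}$ data of infinite mass. Also, at $s=1/2$ our bounds depend on the profile of $u_0$ and not only on its norm.

\medskip
The proof rests on a count of logarithms. Suppose that a rescaled solution has mass $M$, and small energy below frequency $N$. We show that this energy stays small for all time as soon as
\begin{equation}\label{count}
N\gtrsim\log M\,\log\log M ,
\end{equation}
where the I-method takes $N$ to be a power of $M$. Let $\gamma_j$ be the share of $\|u_0\|_{\dot H^{1/2}}^2$ near frequency $2^j$. Rescaling $2^j$ to $N$ gives energy $N\gamma_j$ and $\log M\sim j$, so we need $\gamma_j\,j\log j$ to be small for one large $j$. Such a $j$ exists, because $\sum\gamma_j<\infty$ and $\sum1/(j\log j)=\infty$.

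Almost conservation of a truncated energy comes from \cite{B,CKSTT1}, and long-time estimates proved by induction on frequency from \cite{D2}. The closest work is \cite{SZ}, where the key bilinear estimate expresses the fact that a fast wave crosses the low frequency part of the solution quickly. We use that principle, with a different proof. The splitting into radiation and a smoother part is in the spirit of \cite{D1,R,Tao2}, the gain of regularity in time is in the spirit of \cite{HR}, and norms with the time integration inside go back to \cite{KPV}. What gives (\ref{count}) is truncation in \emph{time} frequency. Two waves of frequency $K$ generate time frequency at most $2K^2$, which corresponds to frequency $\sqrt2K$ rather than $2K$. This leaves room for the losses in the nonlinear estimates.

Notation and known results are collected in \S2. The bilinear estimate is proved in \S3. In \S4 we state the main a priori estimate and split off the radiation, and in \S5 we prove the decay of the remaining part. The energy increment is bounded in \S6, and Theorem \ref{main} is deduced in \S7.

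\section{Preliminaries}
Fix an even cutoff $0\le\phi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take $\phi$ in the Gevrey class of order $3/2$, so that
\begin{equation}\label{gev}
\Big|\int_0^\infty\phi'(t)e^{iat}dt\Big|\lesssim e^{-c|a|^{2/3}} .
\end{equation}
The letters $K,L,N$ denote powers of two, at least $1$ unless otherwise stated. Let
$$P_{\le K}=\phi(|\nabla|/K),\quad P_{>K}=1-P_{\le K},\quad Q_{\le\Lambda}=\phi(i\partial_t/\Lambda),\quad Q_{>\Lambda}=1-Q_{\le\Lambda}.$$
Put $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$. These operators are convolutions with measures of mass $O(1)$, so they are bounded in every translation invariant norm below. The symbol $\omega$ of $i\partial_t$ is the time frequency. A free wave $h=e^{it\Delta}f$ lives on $\omega=|\xi|^2$, and $\|h\|_2$ means $\|f\|_2$.

We write $L^pL^q$ for $L^p_tL^q_x$ and $L^p(J)$ for $L^p_{t,x}(J\times\R^3)$. In $L^q_xL^p_J$ the norm in $t\in J$ is taken first. Set
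$$\Phi(K)=K/\log(eK).$$
For real $K\ge1$, $\Phi(K)$ increases and $\Phi(K)/K$ decreases.

\hd{The Duhamel operator:} Let $\cD H=-i\int_{-\infty}^te^{i(t-s)\Delta}H(s)ds$. We call $t-s$ the lag. Define $\cD_{\le T}$ by inserting $\phi((t-s)/T)$, and let $\cD_{>T}=\cD-\cD_{\le T}$ and $\cD_\tau=\cD_{\le\tau}-\cD_{\le\tau/2}$. Writing the cutoff as a Fourier integral shows that these operators obey the Strichartz estimates, including the endpoint \cite{KT}.

For $\tau\ge1$, intervals $J,J'$ of length at most $\tau$ form a \emph{$\tau$-pair} if $\tau/4\le t-s\le4\tau$ for $t\in J$, $s\in J'$. For such a pair put
$$\cU H(t)=\int_{J'}e^{i(t-s)\Delta}H(s)ds,\qquad t\in J .$$
Tile $\R$ by intervals of length $\tau/8$. On each tile $J$, $\cD_\tau H$ is a sum of $O(1)$ averages of $e^{iat}\cU(e^{-ias}H)$, taken against measures of mass $O(1)$. Each tile occurs $O(1)$ times as a $J'$. Our estimates for $\cU$ are unaffected by such modulations, so they pass to $\cD_\tau$ tile by tile.

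\hd{Known estimates:} The interaction Morawetz estimate \cite{CKSTT2} for solutions of (\ref{nls}) is
\begin{equation}\label{mor}
\|u\|_{L^4(J)}^4\lesssim\|u\|_{L^\infty L^2}^2\|u\|_{L^\infty\dot H^{1/2}}^2 .
\end{equation}
The bilinear restriction theorem \cite{Tao1}, after scaling and a Galilean transformation, says that for $q>3/2$
\begin{equation}\label{tao}
\|h_1h_2\|_{L^q_{t,x}}\lesssim_q\rho^{3-5/q}\|h_1\|_2\|h_2\|_2
\end{equation}
for free waves whose frequencies lie in cubes of side $\sim\rho$ at distance $\sim\rho$.

We also use the standard perturbation theory \cite{Tao}. It follows from the Strichartz estimates and the product rule, with the derivative in $L^2L^6$ and the other two factors in $L^6L^{9/2}$. A bound for $\|u\|_{L^6L^{9/2}}$ on an interval gives there:
\begin{itemize}
\item persistence of $\dot H^s$ regularity, $s\ge0$, in all Strichartz norms;
\item Lipschitz dependence on the data in $\dot H^{1/2}$, $H^{1/2}$ and $H^1$;
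\item scattering, if the interval is $\R$.
\end{itemize}
Since $L^4L^4\cap L^\infty L^6\subset L^6L^{9/2}$, (\ref{mor}) supplies such a bound for $H^1$ data.

\hd{Function spaces:} Fix $M\ge2$. For $g$ with Fourier support in $|\xi|,|\omega|\le2$, let
$$\|g\|_\cG=\|\nabla g\|_{L^\infty L^2}+\|g\|_{L^\infty L^4}+\|(i\partial_t+\Delta)g\|_{L^\infty L^{4/3}}+M^{-1}\|g\|_{L^\infty L^2}.$$
A \emph{weight} is a function $W=g+b$, with norm
$$\|W\|_\cW=\inf\big(\|g\|_\cG+\|b\|_{L^\infty(L^2\cap L^3)}\big).$$
Define
$$\|h\|_X=\sup_{\|W\|_\cW\le1}\|Wh\|_{L^2_{t,x}},\qquad \|H\|_Y=\sup_{\|h\|_X\le1}\iint|Hh| .$$
Then $\|Wf\|_Y\le\|W\|_\cW\|f\|_{L^2_{t,x}}$ and $\|WW'h\|_Y\le\|W\|_\cW\|W'\|_\cW\|h\|_X$. By the inequalities of H\"older, Sobolev and Bernstein, and by duality,
\begin{equation}\label{emb}
\begin{gathered}
\|h\|_X\lesssim\|h\|_{L^2(L^4\cap L^6)}\lesssim\|h\|_{L^2H^1},\qquad \|h\|_X\lesssim M\|h\|_{L^2L^6},\\
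\|H\|_{L^2H^{-1}}+K^{-1}\|P_KH\|_{L^2L^{4/3}}+M^{-1}\|H\|_{L^2L^{6/5}}\lesssim\|H\|_Y .
\end{gathered}
\end{equation}
Testing with $b=K\langle K(x-x(t))\rangle^{-5}$ gives
\begin{equation}\label{linf}
\|P_Kh\|_{L^2L^\infty}\lesssim K^{1/2}\|h\|_X .
\end{equation}
Implicit constants never depend on $M$.

\section{A Bilinear Estimate}
In this section we show that a wave of frequency $K$ interacts boundedly with any weight for a time $e^{C\Phi(K)}$. Throughout, $g,g',b$ have norm at most $1$. We begin by showing that $g$ moves slowly. Fix a real Schwartz function $\psi$ with $\psi\ge1$ on $[-1,1]$ and Fourier support in $[-1,1]$.

\begin{lemma}\label{slow}
Let $\tau\ge1$, $|J|\le\tau$, $t_0\in J$ and $1/\tau\le\nu\le\nu'$. Put $g_{\nu,\nu'}=(Q_{\le\nu'}-Q_{\le\nu})g$ and $V=\psi((t-t_0)/\tau)g_{\nu,\nu'}$. Then
\begin{equation}\label{slow1}
\|Q_{>\nu}g\|_{L^\infty L^2}^2\lesssim\frac1\nu,\quad \|Q_{\le1/\tau}g\|_{L^4_xL^\infty_J}\lesssim1,\quad \|g_{\nu,\nu'}\|^2_{L^2_xL^\infty_J}\lesssim\tau\log\frac{2\nu'}{\nu}.
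\end{equation}
If $a:\R^3\to\R$ satisfies $|\nabla a|^2\lesssim1/\nu'$, then
\begin{equation}\label{trace}
\iint\nu'\langle\nu'(t-a(x))\rangle^{-2}|V|^2dxdt\lesssim\tau .
\end{equation}
\end{lemma}
\pf The function $\partial_tg$ is bounded in $\dot H^{-1}+L^{4/3}$, so $Q_{>\nu}g$ is $O(1/\nu)$ in that space. It is $O(1)$ in the dual space $\dot H^1\cap L^4$, which gives the first bound. The second holds because $\sup_J|Q_{\le1/\tau}g|\lesssim\int\tau^{-1}\langle(s-t_0)/\tau\rangle^{-2}|g(s)|ds$.

Write $(i\partial_t+\Delta)V=R_1+R_2$, where $R_2$ is the term in which $\psi$ is differentiated. In spacetime norms,
$$\|\nabla V\|_2^2+\|V\|_4^4+\nu\|V\|_2^2+\|R_1\|_{4/3}^{4/3}\lesssim\tau,\qquad\|R_2\|_2\lesssim1 .$$
Pair the equation with $\mathrm{sgn}(\omega)V$. The Hilbert transform is bounded on $L^4_t$, so $\iint(\nu+|\omega|)|\hat V|^2\lesssim\tau$. Since $V$ has time frequency $O(\nu')$, the Cauchy--Schwarz inequality in $\omega$ gives the third bound.

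For (\ref{trace}), integrate the identity
$$\partial_t|V|^2+2\nabla\cdot\mathrm{Im}(\bar V\nabla V)=2\,\mathrm{Im}(\bar V(R_1+R_2))$$
against $\Theta=\arctan(\nu'(t-a(x)))$. This yields
$$\iint\Theta_t|V|^2\le2\iint\Theta_t|\nabla a||V||\nabla V|+C\tau\le\frac12\iint\Theta_t|V|^2+C\tau .$$
\done

Write $g^{>\lambda}=g1_{|g|>\lambda}$, $g_1=\sup_J|Q_{\le1/\tau}g|$ and $g_2=\sup_J|Q_{>1/\tau}g|$. On $J$,
\begin{equation}\label{maj}
|g|\le g_1+g_2,\qquad|g^{>\lambda}|\lesssim g_11_{g_1>\lambda/2}+|Q_{>1/\tau}g| .
\end{equation}
Here $\|g_11_{g_1>\lambda/2}\|_2\lesssim1/\lambda$ and $\|g_2\|_2^2\lesssim\tau\log2\tau$. For a given $K$ define
\begin{align*}
\|h\|_{\cA(J)}&=K^{1/2}\|h\|_{L^\infty_xL^2_J}+\|h\|_{L^4_JL^\infty_x},\\
\|H\|_{\cA'(J)}&=\inf_{H=H_1+H_2}\big(K^{-1/2}\|H_1\|_{L^1_xL^2_J}+\|H_2\|_{L^{4/3}_JL^1_x}\big).
\end{align*}
If $\log\tau\lesssim K$ and $W=g^{>\lambda}+b$, H\"older's inequality gives
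\begin{equation}\label{WA}
\|Wh\|_{L^2(J)}\lesssim(\lambda^{-1}+\tau^{1/2})\|h\|_{\cA(J)},\quad\|Wf\|_{\cA'(J)}\lesssim(\lambda^{-1}+\tau^{1/2})\|f\|_{L^2(J)} .
\end{equation}
For $W=b$ the factor improves to $\tau^{1/4}$.

\begin{lemma}\label{lag}
Let $(J,J')$ be a $\tau$-pair. Then
\begin{equation}\label{AA}
\|P_{>K}\cU H\|_{\cA(J)}\lesssim\tau^{-1}\|H\|_{\cA'(J')} .
\end{equation}
If $\log\tau\lesssim K$ and $\lambda,\lambda'\le\tau^{-1/2}$, then
\begin{equation}\label{sharp}
\|g^{>\lambda}P_{>K}\cU(g'^{>\lambda'}f)\|_{L^2(J)}\lesssim\frac{1}{\Phi(K)\tau\lambda\lambda'}\|f\|_{L^2(J')} .
\end{equation}
\end{lemma}
\pf Let $L\ge2K$ and let $\phi_L$ be the symbol of $P_L$. The kernel of $P_Le^{it\Delta}$ is
$$k(t,x)=\frac1{4\pi^2|x|}\int_0^\infty e^{-it\omega}\sin(\sqrt\omega|x|)\phi_L(\sqrt\omega)d\omega .$$
For $t\sim\tau$, outside the region $|x|\sim L\tau$, nonstationary phase gives $|k|\lesssim L^3(L^2\tau+L|x|)^{-20}$. This part is acceptable in every estimate below. We discard it, and regard $k^*=k1_{|x|\sim L\tau}$ as a kernel defined for all $t\in\R$.

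By Plancherel's theorem in $t$, convolution with $k^*$ maps $L^1_xL^2_t$ to $L^\infty_xL^2_t$ with norm $O(1/L\tau)$. For fixed $y$, the function $|x|\int k(t-s,x)H(s,y)ds$ is a one-dimensional free wave in the variable $|x|$, with $L^2$ norm $O(L^{1/2}\|H(\cdot,y)\|_2)$. The one-dimensional $L^4L^\infty$ Strichartz estimate and duality therefore give
\begin{equation}\label{rad}
\|k^**\|_{L^1_xL^2_t\to L^4_tL^\infty_x}+\|k^**\|_{L^{4/3}_tL^1_x\to L^\infty_xL^2_t}\lesssim L^{-1/2}\tau^{-1}.
\end{equation}
Sum these bounds in $L$. The remaining case $L^{4/3}L^1\to L^4L^\infty$ of (\ref{AA}) is the dispersive estimate.

For (\ref{sharp}), it suffices to obtain the bound $\log L/(L\tau\lambda\lambda')$ for $k^*$. Let $\nu=L/\sqrt\tau$. By (\ref{maj}), on $J$,
$$|g^{>\lambda}|\lesssim|V|+U(x)+|Q_{>L\nu}g|,$$
where
$$V=\psi((t-t_0)/\tau)\,g_{1/\tau,\nu},\qquad U=g_11_{g_1>\lambda/2}+\sup_J|g_{\nu,L\nu}| .$$
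By (\ref{slow1}), $\|U\|_2^2\lesssim\lambda^{-2}\log L$. Each of the three terms has $L^2_xL^\infty_J$ norm $O(L^{1/2}/\lambda)$, and the third has $L^4_JL^2$ norm $O(\tau^{1/2}/L)$. Decompose $g'^{>\lambda'}$ on $J'$ in the same way. By (\ref{rad}), the terms that contain $Q_{>L\nu}g$ or $Q_{>L\nu}g'$ contribute $O(1/(L\tau\lambda\lambda'))$.

It remains to bound $f\mapsto V_1k^**(V_2f)$ on $L^2(\R^{1+3})$, where $V_1\in\{V,U\}$ and $V_2\in\{V',U'\}$. Split $k^*=\sum k_n$ smoothly into time frequency intervals of length $\nu$, around points $\omega_n\sim L^2$. Since $V_1,V_2$ have time frequency $O(\nu)$, the resulting operators are almost orthogonal, and it suffices to bound each one.

For $|x|\sim L\tau$ we have $|x|\nu^2L^{-3}\sim1$. So on the $n$th interval $\sqrt\omega|x|$ differs from its linearization by a function with bounded derivatives in $\omega/\nu$. Integrating by parts,
$$|k_n(t,x)|\lesssim\frac1{L\tau}\sum_\pm\nu\Big\langle\nu\Big(t\pm\frac{|x|}{2\sqrt{\omega_n}}\Big)\Big\rangle^{-2}.$$
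Call the right side $\tilde k_n$. By (\ref{trace}) and the bound for $U$, we have $\tilde k_n*|V_1|^2\lesssim\log L/(L\tau\lambda^2)$, and likewise for $V_2$ with $\lambda'$. The claim now follows from
$$|k_n*(V_2f)|^2\lesssim(\tilde k_n*|V_2|^2)(\tilde k_n*|f|^2).$$
\done

We split $g$ by amplitude. Put $g^{\tau,0}=g^{>\tau^{-1/2}}$, and for $j\ge1$ let $g^{\tau,j}$ be the restriction of $g$ to the set where $2^{-j}<\tau^{1/2}|g|\le2^{1-j}$.

\begin{theorem}\label{bil}
Let $T\ge1$, $\log T\lesssim\Phi(K)$, and let $S\subset\R$ have measure at most $T$. Suppose $f,H$ have spatial frequencies $|\xi|\ge K/2$ (with no restriction if $K=1$). Then
$$\|1_Se^{it\Delta}f\|_X\lesssim\|f\|_2,\qquad\|\cD_{\le T}H\|_X+\|\cD_{\le T}H\|_{L^\infty L^2}\lesssim\|H\|_Y .$$
If $\log M\lesssim\Phi(K)$, the same holds with $T=\infty$ and $S=\R$.
\end{theorem}
\pf Weights are bounded in $L^\infty(L^\infty+L^3)$. So the Strichartz estimates handle lags $O(1)$, and hence bounded $K$. After renaming $K/4$ as $K$, the main task is to bound
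$$\Gamma=\sup_{\|W\|_\cW,\|W'\|_\cW\le1}\|WP_{>K}\cD_{\le T}W'\|_{L^2_{t,x}\to L^2_{t,x}},$$
which is finite by (\ref{emb}). By the $TT^*$ argument,
\begin{equation}\label{hom}
\|We^{it\Delta}P_{>K}f\|_{L^2(J)}\lesssim\Gamma^{1/2}\|f\|_2\qquad(|J|\le T).
\end{equation}
Split $\cD_{\le T}$ into lags $O(1)$ and $n\lesssim\Phi(K)$ pieces $\cD_\tau$, where $\tau=T,T/2,\dots$.

Suppose one of the weights is of type $b$. Split the $g$ part of the other at height $\lambda$. Use (\ref{WA}) and (\ref{AA}) above that height, and the Strichartz estimate for $b$ below it. The piece $\cD_\tau$ contributes
$$\lesssim(\lambda^{-1}+\tau^{1/2})\tau^{-3/4}+\lambda\tau^{1/2}.$$
With $\lambda=\tau^{-5/8}$ this is $O(\tau^{-1/8})$, which is summable.

Next consider $g^{\tau,j}P_{>K}\cD_\tau g'^{\tau,j'}$. Its norm is
\begin{itemize}
\item $O(2^{j+j'}/\Phi(K))$ in all cases, by (\ref{sharp});
\item $O(2^{-j-j'})$ if $j,j'\ge1$, by unitarity;
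\item $O(2^{-j-j'}\Gamma^{1/2})$ if exactly one of $j,j'$ is zero, by (\ref{hom}).
\end{itemize}
For fixed $j\ge1$, the functions $g^{\tau,j}$ have boundedly overlapping supports as $\tau$ varies. So the sum in $\tau$ costs a factor $n$, $n^{1/2}$ or $1$, according as two, one or none of the indices vanish. Therefore
$$\Gamma\lesssim1+\frac n{\Phi(K)}+n^{1/2}\sum_j\min\Big(\frac{2^j}{\Phi(K)},2^{-j}\Gamma^{1/2}\Big)\lesssim1+\Gamma^{1/4},$$
and $\Gamma\lesssim1$. This and (\ref{hom}) give the bounds for $\cD_{\le T}$ by duality.

For a general set $S$, the weights $b$ are covered by the Strichartz estimate. For $g$, use $TT^*$ again. Lags up to $T^2$ have just been treated. Longer lags contribute $O(|S|T^{-3/2})$, by the $L^{4/3}\to L^4$ dispersive estimate.

Finally, $\|W\|_{L^\infty L^2}\lesssim M$, so lags beyond $M^4$ contribute $O(M^2\int_{M^4}^\infty t^{-3/2}dt)=O(1)$. This gives the case $T=\infty$. \done

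\section{Removing the Radiation}
We use small absolute constants $\ep$ and $c_0$, and take $N$ large depending on both. Implicit constants, and exponents called $C$, are independent of $\ep,c_0,N$. Let
$$M=e^{c_0\Phi(N)},\qquad m(\rho)=\begin{cases}\rho,&0\le\rho\le N,\\ N^{3/4}\rho^{1/4},&N\le\rho\le N^3,\\ \rho^{1/2},&\rho\ge N^3.\end{cases}$$
Note that $M$ exceeds any fixed power of $N$. Write $m(D)=m(|\nabla|)$, and define
\begin{align*}
\|h\|_Z^2&=\sum_Km(K)^2\big(\|P_Kh\|_X+\|P_Kh\|_{L^\infty L^2}\big)^2,\\
\|H\|_{Z'}^2&=\sum_Km(K)^2\|P_KH\|_Y^2 .
\end{align*}
Since $m(K)\ge K^{1/2}$, interpolation with (\ref{linf}), Bernstein's inequality and the Littlewood--Paley inequality give
\begin{equation}\label{Zemb}
\|h\|_\cW+\|h\|_X+\|h\|_{L^4_{t,x}}+\|h\|_{L^6L^{9/2}}\lesssim\|h\|_Z .
\end{equation}
The following a priori estimate is proved in \S\S4--6. Its forcing term is needed only for data of infinite mass.

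\begin{theorem}\label{apriori}
Let $u\in C(\R;H^1)\cap L^\infty H^1\cap L^2W^{1,6}$ solve $iu_t+\Delta u=\cN=F(u)+F_0$, where $F_0$ is supported in $|t|\le M^{1/40}$ and $\|F_0\|_{Z'}\le M^{-1/10}$. Suppose that
\begin{equation}\label{data}
\|u(0)\|_2^2\le M,\qquad\|m(D)u(0)\|_2+\|P_1u(0)\|_4\le\ep^4 .
\end{equation}
Put $v=Q_{\le N^2}u$ and $w=Q_{>N^2}u$, and suppose that
\begin{equation}\label{boot}
\sup_tE(v(t))\le\ep^4,\qquad\|w\|_Z\le\ep^2 .
\end{equation}
Then (\ref{boot}) holds with the right sides halved, and $\|u\|_{L^6L^{9/2}}\lesssim M^C$.
\end{theorem}

We first record some crude bounds. By (\ref{emb}) and (\ref{boot}), $\|1_{|t|\le M^{1/40}}u\|_X\lesssim M^{1/80}$. Hence $F_0$ changes the mass by $O(1)$. Apply (\ref{mor}) on the two half-lines where $F_0=0$, and use (\ref{boot}) on the interval between them. With (\ref{Zemb}) this gives $\|v\|_{L^4_{t,x}}\lesssim M^C$, and so $\|u\|_{L^6L^{9/2}}\lesssim M^C$. Divide $\R$ into $M^C$ intervals on which the last norm is small. The Strichartz estimates and the mass bound then give $\|u\|_{L^2L^6}\lesssim M^C$.

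Let $g=Q_{\le1}P_1u$. Since $|F(u)|\lesssim|v|^3+|w|^3$, the term $F(u)$ is $O(\ep^3)$ in $L^\infty(L^{4/3}+L^1)$. Bernstein's inequality, (\ref{emb}) and the equation give $\|g\|_\cG\lesssim\ep$. They also show that $\partial_tP_1u$ is $O(\ep)$ in $L^\infty L^2+L^2L^2$, so that $\|Q_{>1}P_1u\|_{L^\infty L^2}\lesssim\ep$. Thus
$$\|u\|_\cW+\|v\|_\cW\lesssim\ep .$$
Finally, $u=e^{it\Delta}u_-+\cD\cN$, where $\|m(D)u_-\|_2\le\sup_t\|m(D)u(t)\|_2\lesssim\ep^2$.

\begin{lemma}\label{tri}
If $u_i=v_i+w_i$ for $i=1,2$, then, with or without complex conjugates,
$$\|ru_1u_2\|_{Z'}\lesssim\|r\|_Z\prod_{i=1,2}\big(\|v_i\|_\cW+\|\nabla v_i\|_{L^\infty L^2}+\|w_i\|_Z\big).$$
\end{lemma}
\pf Frequencies $K<16$ are covered by (\ref{Zemb}). For $K\ge16$, $P_K$ of the product is $P_K$ of a sum of terms in which some factor carries $P_{>K/16}$. If that factor is $r$ or $w_i$, put it in $X$ and use the other two as weights. The sum in $K$ converges because $m(K)K^{-1/4}$ is nondecreasing.

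In the remaining terms the factor is $v_i$, and we may arrange that $r$ carries $P_{\le K/16}$. Use the third factor as a weight. Since $m(K)/K$ is nonincreasing,
$$\sum_Km(K)^2\|P_{\le K/16}r\,P_{>K/16}v_i\|_{L^2_{t,x}}^2\lesssim\|\nabla v_i\|^2_{L^\infty L^2}\Big\|\sum_L\frac{m(L)}L\|P_Lr\|_{L^\infty_x}\Big\|_{L^2_t}^2 .$$
The last norm is $O(\|r\|_Z)$ by (\ref{linf}). \done

We now remove from $u$ the incoming radiation and its effects, for as long as Theorem \ref{bil} allows. Let $R_K=e^{10^5\Phi(K)}$ for $K\le N$, and $R_K=\infty$ for $K>N$.

Put $h_K=e^{it\Delta}P_Ku_-$. For $2\le K\le N$ let
$$S_K=\{t:\|h_K(t)\|_6>R_K^{-1}\|h_K\|_2\}.$$
The Strichartz estimate gives $|S_K|\lesssim R_K^2$. Let $\Pi_K$ be a smooth spacetime multiplier at scale $K$ which equals $1$ on the Fourier support of $h_K$ and is supported where $\omega>0$ and $K/4\le|\xi|,\sqrt\omega\le4K$. Then $e^{it\Delta}u_-=r^0+q^0$, where
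$$r^0=\sum_{2\le K\le N}\Pi_K(1_{S_K}h_K)+\sum_{K>N}h_K,\qquad q^0=h_1+\sum_{2\le K\le N}\Pi_K(1_{S_K^c}h_K).$$
By Theorem \ref{bil}, $\|r^0\|_Z\lesssim\ep^2$. By Theorem \ref{bil} and Lemma \ref{tri}, the equation
$$r=r^0+\sum_KP_K\cD_{\le R_K}G,\qquad G=\cN-F(u-r),$$
is solved by contraction in a ball of $Z$ of radius $O(\ep^2)$. Put $z=u-r$. Then
\begin{equation}\label{z}
z=\cD F(z)+q^0+q^1,\qquad q^1=\sum_{K\le N}P_K\cD_{>R_K}G,
\end{equation}
and
\begin{equation}\label{zb}
\|r\|_Z\lesssim\ep^2,\quad\|G\|_{Z'}\lesssim\ep^4,\quad\|z\|_\cW\lesssim\ep,\quad\|z\|_{L^2L^6}\lesssim M^C .
\end{equation}
The last bound uses (\ref{emb}) and the Strichartz estimate for $r$.

The terms $q^0,q^1$ have very small amplitude at high frequency. By the definition of $S_K$, the $L^{4/3}\to L^4$ dispersive estimate and Bernstein's inequality, for all $a\ge0$ we have
\begin{equation}\label{q}
\|\Pi_K(1_{S_K^c}h_K)\|_{L^\infty(L^4\cap L^\infty)}+\|e^{ia\Delta}P_K\cD_{>R_K}G\|_{L^\infty(L^4\cap L^\infty)}\lesssim K^CR_K^{-1/4}.
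\end{equation}

\section{A Smoothing Estimate}
This section proves the decay of $z$ in time frequency.

\begin{theorem}\label{tail}
For $\Lambda\ge10^5$, $\|Q_{>\Lambda}z\|_{L^\infty L^3}\lesssim e^{-\Phi(\sqrt\Lambda)/7}$.
\end{theorem}

Let $\sigma=0.249$ and $\mu(s)=\max(s^\sigma,s^{1/2})$. For $T\ge1$ define
$$\|f\|_{\cM(T)}=\sup_{|I|\ge1}\frac{\|f\|_{L^2(I)}}{\mu(|I|/T)},\qquad\|h\|_{X(T)}=\sup_{\|W\|_\cW\le1}\|Wh\|_{\cM(T)},$$
where $I$ ranges over intervals. Up to a constant it suffices to test $1\le|I|\le T$. For $T\le T'$,
\begin{equation}\label{TT}
(T'/T)^\sigma\|f\|_{\cM(T)}\le\|f\|_{\cM(T')}\le(T'/T)^{1/2}\|f\|_{\cM(T)} .
\end{equation}
The symbol $\lessapprox$ allows the loss of an absolute power of the largest frequency present.

\begin{lemma}\label{wave}
Let $\tau\ge1$, $\log\tau\lesssim\Phi(K)$ and $|J|=\tau/8$. For a free wave $h$ with frequencies $|\xi|\ge K$ put
$$[h]_\theta=\|h\|_2^{1-\theta}\big(\|h\|_{\cA(J)}+\tau^{-1/2}\|h\|_2\big)^\theta .$$
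Let $1\le|I|\le\tau$ and $\|W\|_\cW\le1$. Then
\begin{equation}\label{w1}
\|Wh\|_{L^2(I\cap J)}\lesssim|I|^{\theta/2}[h]_\theta\qquad(0\le\theta\le1/2).
\end{equation}
If also $|\xi|\lesssim K$, $\|b\|_{L^\infty L^2}\le1$ and $\|b\|_{L^\infty L^3}\le\rho\le1$, then
\begin{equation}\label{w2}
\|h\|_{L^\infty_JL^4}\lessapprox[h]_{2\sigma},\quad\|h\|_{L^4(J)}\lessapprox[h]_\sigma,\quad\|bh\|_{L^2(I\cap J)}\lesssim(\rho^2|I|)^\sigma[h]_{2\sigma}.
\end{equation}
Finally, for a $\tau$-pair $(J,J')$, $P_{>K}\cU(Wf)$ is a sum of free waves $h_j$ with
\begin{equation}\label{w3}
\sum_j[h_j]_\theta\lesssim_\theta\tau^{-\theta/2}\|f\|_{L^2(J')}\qquad(0\le\theta<1/2).
\end{equation}
\end{lemma}
\pf Let $\alpha=|I|^{1/2}\|h\|_{\cA(J)}$. Splitting $g$ at height $\lambda$ and using (\ref{WA}),
$$\|Wh\|_{L^2(I\cap J)}\lesssim(1+\lambda^{-1}|I|^{-1/2})\alpha+\lambda|I|^{1/2}\|h\|_2 .$$
The left side is also $O(\|h\|_2)$, by Theorem \ref{bil}. Optimizing in $\lambda$ gives the bound $\min(\|h\|_2,\alpha^{1/2}\|h\|_2^{1/2})$, and (\ref{w1}) follows. Similarly $\|bh\|_{L^2(I\cap J)}\lesssim\min(\rho\|h\|_2,\alpha)$. This gives the last bound in (\ref{w2}), since $1-2\sigma\ge2\sigma$.

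If $|\xi|\lesssim K$, Sobolev embedding in $t$ and the identity $h_t=i\Delta h$ give $\|h\|_{L^\infty(J)}\lessapprox\|h\|_{\cA(J)}$. The first bound in (\ref{w2}) follows by interpolation and Bernstein's inequality.

For the second, decompose $|h|^2$ into dyadic spatial frequencies $\beta$, as in \cite{TVV}. By the Bernstein and Strichartz estimates, the frequencies below $1/\tau$ have $L^2_{t,x}$ norm $O(\tau^{-1/2}\|h\|_2^2)$. Let $n_\beta$ be the piece at frequency $\beta$, where $1/\tau\lesssim\beta\lesssim K$. Split $h$ into frequency cubes of side $\beta/100$. Only pairs of cubes at distance $\sim\beta$ contribute to $n_\beta$. So (\ref{tao}) with $q=2-2\sigma>3/2$ gives
$$\|n_\beta\|_{L^q_{t,x}}\lesssim\beta^{3-5/q}\|h\|_2^2 .$$
On the other hand, $\partial_t|h|^2=-2\nabla\cdot\mathrm{Im}(\bar h\nabla h)$, so
$$\|n_\beta\|_{L^\infty(J)}\lesssim\tau^{-1}\|n_\beta\|_{L^\infty_xL^1_J}+\|\partial_tn_\beta\|_{L^\infty_xL^1_J}\lesssim K\beta\|h\|^2_{L^\infty_xL^2_J}.$$
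Interpolating, $\|n_\beta\|_{L^2(J)}\lessapprox\beta^{q-3/2}[h]_\sigma^2$, which is summable in $\beta$.

For (\ref{w3}), take $h_j=P_{>K}\cU(g^{\tau,j}f)$, with $bf$ included in $j=0$. Then $\|h_j\|_2\lesssim2^{-j}\|f\|_{L^2(J')}$, by unitarity for $j\ge1$ and by Theorem \ref{bil} for $j=0$. By (\ref{WA}) and (\ref{AA}), $\|h_j\|_{\cA(J)}\lesssim2^j\tau^{-1/2}\|f\|_{L^2(J')}$. \done

Let $1\le T\lesssim e^{500\Phi(K)}$. Let $\cQ$ be convolution in time with a measure of mass $O(1)$, whose symbol vanishes for $|\omega|<10^4K^2$. We say that $\cQ$ has \emph{size} at most $B$ at level $(K,T)$ if $\cQ F(z)=\cQ H$ for some $H=\sum W_if_i$ with
$$\sum\|W_i\|_\cW\|f_i\|_{\cM(T)}\le B,\qquad\sup_{|J|=T}\|H\|_{\cA'(J)}\le B\,T^{1/2}.$$
Changing $T$ by a bounded factor changes the size by a bounded factor.

Two kinds of terms will occur in $H$. Their contributions to the size are
\begin{align}
\lesssim\|W\|_\cW^2\big(\|\zeta\|_{X(T)}+\|\zeta\|_{L^\infty L^2}\big)&\quad\text{if }|H|\le|W|^2|\zeta|,\label{s1}\\
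\lesssim\|W\|_\cW\big(\|f\|_{\cM(T)}+\|f\|_{\cM(T)}^{1/2}\big)&\quad\text{if }|H|\le|Wf|,\ \|f\|_{L^\infty L^1}\lesssim1.\label{s2}
\end{align}
Only the $\cA'$ bounds need comment. For (\ref{s1}), use $|W|^2\lesssim g_1^2+(g_2+|b|)|W|$, and put $g_1^2\zeta$ and $g_2W\zeta$ in $L^1_xL^2_J$ and $bW\zeta$ in $L^{4/3}_JL^1_x$. For (\ref{s2}), use $L^{4/3}_JL^1_x$ throughout, with $\|gf\|_1\le\|g\|_4\|f\|_1^{1/2}\|f\|_2^{1/2}$.

We use the following bands of time frequency. Choose $\chi\in C_c^\infty(-1,1)$, equal to $1$ near $0$, with $\sum_{k\in\mathbf Z}\chi(\cdot-k)=1$. Put
$$\cQ_k=\chi(\mathrm{sgn}(\omega)|\omega|^{1/2}-k),\qquad z_k=\cQ_kz .$$
For $|k|\ge101$, $\cQ_k$ is an admissible $\cQ$ for the $K$ with $100K\le|k|-1<200K$. We always use this $K$ with $\cQ_k$. Since $z$ is a weight, $\|z_k\|_{L^\infty(L^2\cap L^3)}\lesssim\ep$.

\begin{lemma}\label{size}
If $\cQ$ has size at most $B$ at level $(K,T)$, then
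\begin{equation}\label{T1}
\|\cQ z\|_{X(T)}\lesssim B+K .
\end{equation}
If moreover $\cQ=\cQ_k$ and $B\lesssim K$, then for $b,\rho$ as in Lemma \ref{wave},
\begin{equation}\label{T2}
\|z_k\|_{L^\infty L^4}+\sup_{|J|=T}\|z_k\|_{L^4(J)}^2\lessapprox T^{-\sigma},\qquad\|bz_k\|_{\cM(T/\rho^2)}\lessapprox1 .
\end{equation}
If in addition $k<0$, then
\begin{equation}\label{T3}
\|\langle\nabla\rangle z_k\|_{\cM(T)}\lessapprox1,\qquad\|z_k\|_{L^\infty H^1}\lessapprox T^{-\sigma}.
\end{equation}
\end{lemma}
\pf \textbf{Away from the paraboloid.} Let $P=P_{\le K}$. When $\cQ=\cQ_k$ we also allow $P=P_{>10^4K}$, and $P=1$ if $k<0$. In each case $P\cQ q^0=0$, and $|\omega-|\xi|^2|\gtrsim K^2+|\xi|^2$ on the support of $P\cQ$.

On this support, $\cD$ agrees with a convolution in time whose kernel maps $H^{-1}$ to $H^1$ with norm $O(K^2\langle K^2t\rangle^{-2})$. Also $\|Wf\|_{H^{-1}}\lesssim\|W\|_\cW\|f\|_2$ at each time. By (\ref{gev}), the symbol of $\cD_{>R}$ is $O(\exp(-c|\omega-|\xi|^2|^{2/3}))$ there, uniformly in $R\ge1$. Hence $\|P\cQ q^1\|_{L^2H^1}\lesssim e^{-cK^{4/3}}\lesssim T^{-1}$. By (\ref{z}),
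$$\|\langle\nabla\rangle P\cQ z\|_{\cM(T)}\lesssim B+1 .$$
For these pieces (\ref{T1})--(\ref{T3}) follow from Sobolev embedding and, when $\cQ=\cQ_k$, Bernstein's inequality in time.

It remains to treat $P=P_{>K}$ in (\ref{T1}), and $P=P_{\le10^4K}P_{>K}$ in (\ref{T2}). Write
$$P\cQ z=\cQ P\cD_{\le T}H+P\cD_{>T}\cQ F(z)+P\cQ(q^0+q^1).$$
By (\ref{q}), the last term is $O(T^{-1})$ in $L^\infty(L^4\cap L^\infty)$. Any such function obeys (\ref{T1}) and (\ref{T2}).

\hd{Lags up to $T$.} It suffices to estimate $P\cD_{\le T}(Wf)$ when $\|W\|_\cW=\|f\|_{\cM(T)}=1$. Fix $I$ with $1\le|I|\le T$. By Theorem \ref{bil}, lags $O(|I|)$ contribute $O((|I|/T)^\sigma)$ to $\|1_I\,\cdot\|_X$. By (\ref{w1}) and (\ref{w3}) with $\theta=0.499$, the larger lags contribute
$$\sum_{|I|\le\tau\le T}(|I|/\tau)^{0.2495}(\tau/T)^\sigma\lesssim(|I|/T)^\sigma .$$
This proves (\ref{T1}) for this term.

In (\ref{T2}) the $O(K)$ dyadic lags may be treated separately. On a tile of length $\tau/8$, let $a\lesssim(\tau/T)^\sigma$ be the $L^2$ norm of $f$ on the corresponding intervals $J'$. By (\ref{w2}) and (\ref{w3}), the piece $P\cD_\tau(Wf)$ has $L^\infty L^4$ norm $\lessapprox a\tau^{-\sigma}\lesssim T^{-\sigma}$ on this tile. The fourth power of its $L^4$ norm on the tile is $\lessapprox a^4\tau^{-2\sigma}\lesssim a^2T^{-2\sigma}$. Moreover $\sum a^2\lesssim1$ over the tiles meeting an interval of length $T$. This gives the first estimate in (\ref{T2}). Lags $O(1)$ obey the same bounds, by the Strichartz and Bernstein estimates.

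For the product with $b$, lags $\tau\ge|I|$ contribute $\lessapprox(\rho^2|I|/T)^\sigma$ on $I$, by (\ref{w2}) and (\ref{w3}). Each lag $\tau\le|I|$ contributes $O(\rho(|I|/T)^\sigma)$, by Theorem \ref{bil} and the $L^2L^6$ Strichartz estimate. We obtain $(\rho^2|I|/T)^\sigma$ for $|I|\le T$, and $\rho$ for $|I|=T$. Together these are the bound in $\cM(T/\rho^2)$.

\hd{Lags beyond $T$.} For any source $\tilde H$,
$$\cD_{>T}\tilde H(t)=-\int_{-\infty}^tT^{-1}\phi'((t-s)/T)\,e^{i(t-s)\Delta}(\cD\tilde H)(s)ds .$$
Fix $J$ with $|J|=T/8$. By (\ref{z}) and (\ref{q}), up to another error $O(T^{-1})$ in $L^\infty(L^4\cap L^\infty)$, it suffices to estimate on $J$ the free waves
$$h(t)=e^{i(t-s)\Delta}P\cQ(z-q^0)(s),$$
where $s$ lies to the left of $J$ at distance $\sim T$. Directly from this formula, $\|h\|_2\lesssim1$.

To bound $\|h\|_{\cA(J)}$, use instead $z-q^0=\cD F(z)+q^1$ and split the Duhamel integral by lag. On an interval of length $\tau\ge T$, $\cQ H$ has $\cA'$ norm $O(B\tau T^{-1/2})$. So by (\ref{AA}), each of the $O(K)$ dyadic lags between $T$ and $T^2$ contributes $O(BT^{-1/2})$.

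For longer lags, write $z=g+b$. Then $\cQ F(z)=\cQ(F(z)-F(g))$, which is bounded in $L^\infty L^1$. By the dispersive estimate these lags contribute $O(T^{-1})$ in $L^\infty_{t,x}$, as does $q^1$. Hence
$$\|h\|_{\cA(J)}\lesssim K(B+1)T^{-1/2},\qquad[h]_\theta\lesssim(K(B+1))^\theta T^{-\theta/2}.$$
Apply Lemma \ref{wave}, with $\theta=2\sigma$ in (\ref{w1}), and the Strichartz estimate for $bh$ when $|I|=T$. Since $(K(B+1))^{2\sigma}\lesssim B+K$, this gives (\ref{T1}) and (\ref{T2}). \done

\begin{lemma}\label{prod}
Suppose that $\zeta_1,\zeta_2$ are bounded in $L^\infty(L^2\cap L^3)$ and obey (\ref{T2}) with $T=e^{\ell_1}$ and $T=e^{\ell_2}$ respectively, where $\ell_1\ge\ell_2$. Then
$$\|\zeta_1\zeta_2\|_{\cM(T)}\lessapprox1,\qquad\log T=(\ell_1^2+\ell_2^2)^{1/2}+\ell_2/100 .$$
\end{lemma}
\pf Suppose first that $\ell_2\le0.7\ell_1$. By interpolation, $\|\zeta_2\|_{L^\infty L^3}\lessapprox e^{-2\sigma\ell_2/3}$. Taking $b$ to be a multiple of $\zeta_2$ in (\ref{T2}) gives the bound with $\log T=\ell_1+0.332\ell_2$. This suffices, because $\sqrt{1+x^2}\le1+0.316x$ for $0\le x\le0.7$.

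Now suppose that $\ell_2\ge0.7\ell_1$. Put $T_i=e^{\ell_i}$ and $T_i'=T_i^{1+2\sigma}$, so that $T_2\le T_1\le T_2'$. For $|I|\le T_i$, (\ref{T2}) gives
$$\|\zeta_i\|_{L^4(I)}^2\lessapprox\min(T_i^{-\sigma},|I|^{1/2}T_i^{-2\sigma})\le(|I|/T_i')^\sigma .$$
For $|I|\ge T_i$ it gives $\|\zeta_i\|_{L^4(I)}^2\lessapprox(|I|/T_i')^{1/2}$. Thus both functions obey the bound with exponent $\sigma$ when $|I|\le T_1$, and both obey the bound with exponent $1/2$ when $|I|\ge T_1$. H\"older's inequality gives the lemma with $\log T=0.749(\ell_1+\ell_2)$. This suffices, because $0.749(1+x)\ge\sqrt{1+x^2}+0.01x$ for $0.7\le x\le1$. \done

\noindent\emph{Proof of Theorem \ref{tail}:} Let $A$ be a large absolute constant, fixed below. Implicit constants may depend on $A$, but the powers hidden in $\lessapprox$ do not. We choose $\ep$ after $A$.

\hd{Polynomial decay.} For dyadic $K\ge1/4$, let $\zeta^K=Q_{>10^4K^2}z$ and $a_K=\|\zeta^K\|_{X(T)}$, where $T=\max(K,1)^A$. Since $z=v+w-r$ and $\|Q_{>625}v\|_{L^\infty H^1}\lesssim1$, we have $a_{1/4},a_{1/2}\lesssim1$.

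For $K\ge1$, $F(z-\zeta^{K/4})$ has time frequency below $10^4K^2$. So we may take $H=F(z)-F(z-\zeta^{K/4})$ for any admissible $\cQ$. By (\ref{s1}), the size at level $(K,K^A)$ is $O(\ep^2(1+a_{K/4}))$. By (\ref{T1}),
$$a_K\lesssim\ep^2(1+a_{K/4})+K,$$
and so $a_K\lesssim K$. It follows that $\cQ_k$ has size $O(\ep^2|k|)$ at level $(K,|k|^A)$.

\hd{The induction.} For an integer $n\ge0$ put
$$\ell(x)=A\log x+\min(\Phi(x),n),\qquad T_k=e^{\ell(|k|)} .$$
We claim that for every $n$ and all $|k|\ge101$,
\begin{equation}\label{claim}
\cQ_k\text{ has size at most }|k|\text{ at level }(K,T_k).
\end{equation}
Granting this, let $n\to\infty$ in (\ref{T2}) and interpolate with $L^2$. We get $\|z_k\|_{L^\infty L^3}\lessapprox|k|^{-A/7}e^{-\Phi(|k|)/7}$. Summing in $k$ proves the theorem.

The polynomial decay gives (\ref{claim}) for $n=0$. It also gives (\ref{claim}) for $|k|\le10^5$ and every $n$, since then $T_k\sim|k|^A$. Suppose that (\ref{claim}) holds for $n-1$. Then it holds for $n$ with $O(|k|)$ in place of $|k|$, so Lemma \ref{size} applies to every band. It suffices to improve the size to $O(\ep^c|k|)$ for $|k|>10^5$.

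For $x\ge3$, $\ell$ is increasing and Lipschitz, and $\ell(x)/x$ decreases. Therefore
\begin{equation}\label{sub}
|k|\le\Big(\sum k_i^2\Big)^{1/2}+O(1)\ \Longrightarrow\ \ell(|k|)\le\Big(\sum\ell(|k_i|)^2\Big)^{1/2}+O(1).
\end{equation}

Write $z=z_{lo}+\sum_j\zeta_j$, where $z_{lo}=Q_{\le|k|}z$ and $\zeta_j=Q_{>|k|}z_j$. Only $|j|+1\ge|k|^{1/2}$ occur, and $\zeta_j$ obeys the same bounds as $z_j$. Expand $F(z)$, and let $H$ be the sum of the terms that $\cQ_k$ does not annihilate. The term $F(z_{lo})$ is annihilated.

A term with exactly one factor $\zeta_j$ has $||j|-|k||\le10$, so $T_j\sim T_k$. By (\ref{s1}) and (\ref{T1}), these terms contribute $O(\ep^2|k|)$.

Every other term has two or three factors $\zeta_{k_i}$. Order them so that $|k_1|\ge|k_2|\ge|k_3|$, and put $\ell_i=\ell(|k_i|)$. Then $|k|\lesssim|k_1|$. Also $|k_2|\gtrsim|k_1|^{1/2}$, because $|k_2|\sim|k_1|$ when $|k_1|>10|k|$. We will write each term as $Wf$, where $f$ is a product of two $\zeta$'s, $\|W\|_\cW\lesssim\ep$, and
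\begin{equation}\label{goal}
\|W\|_\cW\|f\|_{\cM(T_k)}\lessapprox\ep^c|k_1|^{-cA}.
\end{equation}
Here $c>0$ does not depend on $A$. For $A$ large, (\ref{s2}) then bounds the contribution of the term by $O(\ep^{c}|k_1|^{-10})$, after decreasing $c$. This is summable over $k_1,k_2,k_3$, and (\ref{claim}) follows.

\hd{Case 1: the third factor is $z_{lo}$, or $|k|\le|k_1|$, or all $k_i>0$.} In this case $|k|\le(k_1^2+k_2^2)^{1/2}+O(1)$. When all $k_i>0$, this holds because time frequencies combine as $\omega-\omega'+\omega''$. Take $f=\zeta_{k_1}\zeta_{k_2}$ and let $W$ be the third factor. Lemma \ref{prod}, (\ref{sub}) and (\ref{TT}) give $\|f\|_{\cM(T_k)}\lessapprox e^{-\sigma\ell_2/100}$, which proves (\ref{goal}).

\hd{Case 2: there are three $\zeta$'s, $|k|>|k_1|$, and some $k_a<0$.} Now every $\ell_i\ge\frac A2\log|k_1|-O(1)$. Let $b,d$ be the other two indices, with $\ell_b\ge\ell_d$, and put $\ell_*=(\ell_b^2+\ell_d^2)^{1/2}$. By (\ref{sub}), $\ell(|k|)\le(\ell_a^2+\ell_*^2)^{1/2}+O(1)$.

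\smallskip\noindent\emph{Case 2(a), $\ell_a\le1.3\ell_*$:} Then $\ell(|k|)\le\ell_*+0.493\ell_a+O(1)$. Take $W=\zeta_{k_a}$ and $f=\zeta_{k_b}\zeta_{k_d}$. Lemma \ref{prod} and (\ref{TT}) give $\|f\|_{\cM(T_k)}\lessapprox e^{0.2465\ell_a}$. By (\ref{T3}),
$$\|W\|_\cW\lessapprox\min(\ep,e^{-\sigma\ell_a})\le\ep^{0.001}e^{-0.248\ell_a},$$
and (\ref{goal}) follows.

\smallskip\noindent\emph{Case 2(b), $\ell_a>1.3\ell_*$:} Then
$$\ell(|k|)\le\ell_a+0.341\ell_*+O(1)\le\ell_a+0.483\ell_b+O(1).$$
Take $W=\zeta_{k_d}$ and $f=\zeta_{k_a}\zeta_{k_b}$. Put $\zeta_{k_a}$ in $L^2_IL^4$ by (\ref{T3}), and $\zeta_{k_b}$ in $L^\infty L^4$ by (\ref{T2}). This gives $\|f\|_{\cM(T_{k_a})}\lessapprox e^{-\sigma\ell_b}$. By (\ref{TT}), $\|f\|_{\cM(T_k)}\lessapprox e^{-0.007\ell_b}$, and (\ref{goal}) follows. \done

\section{Energy Increment}
We now finish the proof of Theorem \ref{apriori}. Let $\Lambda_0=N^2/1000$. For $\Lambda\in\{\Lambda_0,N^2\}$ put $w_\Lambda=Q_{>\Lambda}u$, so that $w=w_{N^2}$.

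\begin{lemma}\label{high}
If $c_0$ is small enough, then
$$\|w_\Lambda\|_X\lesssim\ep^2/N,\qquad\|w\|_Z\lesssim\ep^4+\|m(D)w(0)\|_2 .$$
\end{lemma}
\pf We first show that
\begin{equation}\label{QN}
\|Q_{>\Lambda}\cN\|_{Z'}\lesssim\ep^4 .
\end{equation}
Since $\cN=G+F(z)$, only $F(z)$ needs attention. The operator $Q_{>\Lambda}$ annihilates $F(Q_{\le\Lambda/8}z)$. So Theorem \ref{tail} and (\ref{zb}) give
\begin{equation}\label{tiny}
\|Q_{>\Lambda}F(z)\|_Y\lesssim\|z\|_{L^2L^6}\|Q_{>\Lambda/8}z\|_{L^\infty L^3}\lesssim M^Ce^{-c\Phi(N)} .
\end{equation}

For $K\ge16N$ we have $P_Kz=P_K\cD F(z)$. By Theorem \ref{bil},
$$\|P_Kz\|_X\lesssim\|P_KF(z)\|_Y\lesssim\ep^2\sum_{L\ge K/8}\|P_Lz\|_X .$$
Multiply by $\min(K,(RK)^{1/2})$ and take the supremum in $K$. The supremum is finite, because $u\in L^2W^{1,6}$ and $r\in Z$. Absorb the right side, using $\|z\|_X\lesssim M^C$ for $K<16N$, and let $R\to\infty$. This gives $\|P_Kz\|_X\lesssim M^C/K$, and hence $\|P_KF(z)\|_Y\lesssim M^C/K$, for all $K$.

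Interpolate this with (\ref{tiny}), and use $m(K)\le NK^{1/2}$. We obtain $\|Q_{>\Lambda}F(z)\|_{Z'}\lesssim M^Ce^{-c\Phi(N)}$ with new absolute constants $C,c$. Fix $c_0=c/(2C)$. Then (\ref{QN}) holds for large $N$.

For $K\le N/128$, $P_Kw_\Lambda$ is obtained from $P_KQ_{>\Lambda}\cN$ by the multiplier $(\omega-|\xi|^2)^{-1}$, which is $O(1/|\omega|)$ on the relevant support. Plancherel's theorem, the Cauchy--Schwarz inequality in $\omega$, and (\ref{emb}) give
$$(N/K)^2\|P_Kw_\Lambda\|_X+(N/K)\|P_Kw_\Lambda\|_{L^\infty L^2}\lesssim\|P_KQ_{>\Lambda}\cN\|_Y .$$
For $K>N/128$, apply Theorem \ref{bil} with $T=\infty$ to Duhamel's formula, started either at $-\infty$ or at $0$:
$$\|P_Kw_\Lambda\|_X+\|P_Kw_\Lambda\|_{L^\infty L^2}\lesssim\min(\|P_Ku_-\|_2,\|P_Kw_\Lambda(0)\|_2)+\|P_KQ_{>\Lambda}\cN\|_Y .$$
Sum in $K$ using (\ref{QN}) and $\sum_{K>N/128}1/m(K)\lesssim1/N$. \done

\begin{lemma}\label{init}
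$E(v(0))\lesssim\ep^8$ and $\|m(D)w(0)\|_2\lesssim\ep^4$.
\end{lemma}
\pf Insert Duhamel's formula from time $0$ into the convolution that defines $v(0)$. This gives
$$v(0)=\phi(-\Delta/N^2)u(0)+\int a(s,D)\cN(s)ds .$$
Up to a unimodular factor, $a(s,\xi)$ is the integral of $e^{-it|\xi|^2}$ against the kernel of $Q_{\le N^2}$, taken over $t>s$ if $s>0$ and over $t<s$ if $s<0$. One integration by parts gives $|a(s,\xi)|\lesssim\langle N^2s\rangle^{-2}\langle\xi/N\rangle^{-2}$. The $H^1$ norm of the integral is therefore
$$\lesssim N^{-1}\|F(v)\|_{L^\infty L^2}+N\|\cN-F(v)\|_{L^2H^{-1}}\lesssim\ep^6+N(\ep^2\|w\|_X+\|F_0\|_Y)\lesssim\ep^4 .$$
With (\ref{data}), this gives $\|\nabla v(0)\|_2+\|v(0)\|_4\lesssim\ep^4$. The second claim follows from $w(0)=u(0)-v(0)$ and $m(\rho)\le\rho$. \done

\begin{lemma}\label{incr}
For every $t_1\in\R$, $|E(v(t_1))-E(v(0))|\lesssim\ep^5$.
\end{lemma}
\pf Since $iv_t+\Delta v=Q_{\le N^2}\cN$,
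$$\frac d{dt}E(v)=\mathrm{Re}\langle v_t,H-Q_{\le N^2}F_0\rangle,\qquad H=Q_{>N^2}F(u)-(F(u)-F(v)).$$
We have $\|v_t\|_{L^\infty(L^4\cap L^6)}\lesssim N^2$. By (\ref{emb}), $F_0$ contributes $O(N^2M^{1/80}M^{-1/10})$, which is negligible.

Split $v=v^l+v^h$, where $v^l=Q_{\le\Lambda_0}u$ and $v^h=Q_{\le N^2}w_{\Lambda_0}$. By Lemma \ref{high} and Bernstein's inequality in time,
$$\|v^h\|_X+N^{-2}\|v^h_t\|_X\lesssim\ep^2/N,\qquad\|v^l_t\|_\cW+\|v^l_t\|_{L^\infty(L^4\cap L^6)}\lesssim N^2\ep .$$
Since $Q_{>N^2}F(v^l)=0$, both terms of $H$ have $Y$ norm $O(\ep^4/N)$. So $v^h_t$ contributes $O(\ep^6)$.

For $v^l_t$, write $H=H_1+H_2$, where
$$H_1=Q_{>N^2}F(u)-2|v^l|^2w-(v^l)^2\bar w .$$
Then $|H_2|\lesssim|w|(|w|+|v^h|)(|v^l|+|v^h|+|w|)$. Pair $v^l_t$ with $w$, and the last factor with the middle one, to get
$$\iint|v_t^l||H_2|\lesssim N^2\ep\cdot\ep\cdot(\ep^2/N)^2=\ep^6 .$$

The function $\langle v_t^l,H_1\rangle$ has time frequency at least $N^2/2$. In its integral over the interval $I$ between $0$ and $t_1$, we may therefore replace $1_I$ by $\kappa=Q_{>N^2/4}1_I$. Since $\|\kappa\|_{L^2}\lesssim1/N$, this integral is at most
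$$\|\kappa v^l_t\|_X\|H_1\|_Y\lesssim N\ep\cdot\ep^4/N=\ep^5 .$$
\done

The three lemmas give $\sup_tE(v(t))\lesssim\ep^5$ and $\|w\|_Z\lesssim\ep^4$. For small $\ep$, this proves Theorem \ref{apriori}.

\section{Global Well-posedness and Scattering}
\noindent\emph{Proof of Theorem \ref{main}:} Let $u_0\in\dot H^{1/2}$, and put
$$\gamma_j=\int\min\big(2^{-j}|\xi|,(2^{-j}|\xi|)^{-1/2}\big)|\xi||\hat u_0(\xi)|^2d\xi .$$
Then $\sum_j\gamma_j\lesssim\|u_0\|^2_{\dot H^{1/2}}$. Hence $\gamma_j\,j\log j\to0$ along some sequence $j\to\infty$.

For $j$ in this sequence, let $N$ be the least power of two for which $M=e^{c_0\Phi(N)}\ge2^{100j}$. Then $N\sim_{c_0}j\log j$. Put $\lambda=2^j/N$ and $f(x)=\lambda^{-1}u_0(x/\lambda)$. From the definition of $m$, and the embedding $\dot H^{3/4}\subset L^4$,
\begin{align*}
\|m(D)f\|_2^2&\lesssim N\gamma_j+\int_{|\xi|\ge\lambda}|\xi||\hat u_0|^2d\xi,\\
\|P_1f\|_4^2&\lesssim\int_{|\xi|\le2\lambda}(|\xi|/\lambda)^{1/2}|\xi||\hat u_0|^2d\xi .
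\end{align*}
Both tend to zero along the sequence. So for large $j$ the second condition in (\ref{data}) holds for $f$, and for all its Littlewood--Paley truncations.

\hd{Data in $H^s$.} If $u_0\in H^{1/2}$, then also $\|f\|_2^2=\lambda\|u_0\|_2^2\le M$ for large $j$. Fix such a $j$. For $0\le\theta\le1$, solve (\ref{nls}) with data $\theta P_{\le n}f$. The solution depends continuously on $\theta$ in $L^\infty H^1\cap L^2W^{1,6}$. By (\ref{emb}), so do the left sides of (\ref{boot}), and they vanish at $\theta=0$.

Theorem \ref{apriori} with $F_0=0$ now shows that (\ref{boot}) holds up to $\theta=1$. Thus $\|u\|_{L^6L^{9/2}}\lesssim M^C$, uniformly in $n$. By the perturbation theory of \S2, these solutions converge as $n\to\infty$ to a global solution with data $f$ and the same bound. Undo the scaling. Persistence of regularity then gives the $H^s$ bound and scattering, for every $s\ge1/2$ with $u_0\in H^s$.

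When $s>1/2$, the quantities above decay exponentially in $j$, uniformly on bounded subsets of $H^s$. In that case the bounds depend only on $s$ and $\|u_0\|_{H^s}$.

\hd{Data in $\dot H^{1/2}$.} Let $f_n=P_{\le n}P_{>1/n}f$, $\eta=M^{-1/2}$ and $T=M^{1/40}$. Let $y$ solve (\ref{nls}) with data $P_{\le\eta}f_n$. Since $\eta\lambda\to0$, these data are small in $\dot H^{1/2}$ for large $j$. Hence $\|y\|_{L^6L^{9/2}}\lesssim1$, and $\|y\|_{L^\infty\dot H^s}\lesssim\eta^{s-1/2}$ for $1/2\le s\le2$. In particular,
$$\|y\|_{L^\infty(L^4\cap L^\infty)}+\|P_{>1}y\|_{L^\infty H^2}\lesssim M^{-1/8}.$$
Let $u$ have data $\theta P_{>\eta}f_n$ and solve $iu_t+\Delta u=F(u)+F_0$, where
$$F_0=1_{|t|\le T}\big(F(u+y)-F(u)-F(y)\big).$$
Thus $u+y$ is an $H^1$ solution of (\ref{nls}) for $|t|\le T$, and $u$ is one for $|t|\ge T$. So $u$ exists globally, depends continuously on $\theta$ as before, and vanishes when $\theta=0$. Its initial mass is at most $C(u_0)/\eta\le M$, so (\ref{data}) holds.

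We check that (\ref{boot}) implies $\|F_0\|_{Z'}\le M^{-1/10}$. The bound $\|u\|_\cW\lesssim\ep$ in \S4 used $F_0$ only through the norm of $P_1F_0$ in $L^\infty L^{4/3}+L^2L^{4/3}$. Here that norm is $O(M^{-1/8})$, directly from (\ref{boot}) and the bounds on $y$. So $u$ and its projections are weights of norm $O(1)$. Also $y^2$ is a weight of norm $O(M^{-1/4})$, being small in $L^\infty(L^2\cap L^3)$.

Let $\tilde y=1_{|t|\le T}y$. Then
$$\|F_0\|_Y\lesssim\|\tilde y\|_X+\|\tilde y^2\|_{L^2_{t,x}}\lesssim T^{1/2}M^{-1/8}.$$
For $K\ge16$, one factor in $P_KF_0$ carries $P_>=P_{>K/16}$. Up to low frequency projections on the other factors, the terms are
$$u^2P_>\tilde y,\qquad u\,(\tilde yP_>y),\qquad u\,(\tilde yP_>u),\qquad y^2\,(1_{|t|\le T}P_>u).$$
Use the leading factors as weights. This gives
$$\|P_KF_0\|_Y\lesssim T^{1/2}M^{-1/8}\big(K^{-1}+\|P_>w\|_{L^\infty L^2}\big).$$
Therefore $\|F_0\|_{Z'}\lesssim NT^{1/2}M^{-1/8}$, which is at most $M^{-1/10}$ for large $N$.

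Theorem \ref{apriori} and continuity in $\theta$ now bound the solution $u+y$ with data $f_n$ in $L^6L^{9/2}([-T,T]\times\R^3)$, uniformly in $n$. Letting $n\to\infty$, the solution with data $f$ exists on $[-T,T]$. So the solution with data $u_0$ exists for $|t|\le T/\lambda^2$. Since $T/\lambda^2\ge2^{j/2}$ and $j$ may be taken arbitrarily large, it is global. \done

\end{document}
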